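\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\I}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\M}{\mathsf M}
\newcommand{\Vt}{{\mathsf V^2}}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\var}{var}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title[Quadratic-cubic Klein-Gordon equations]{Scattering at all energies for the quadratic-cubic Klein-Gordon equations}
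\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Klein-Gordon equation with nonlinearity $u^2-\la u^3$ in 2D, 3D and 4D. The repulsivity condition behind the Morawetz estimates fails for every $\la$. For $\la\ge3$ we prove that every finite energy solution scatters, with no assumption of size, symmetry or decay. In 2D and 3D, after adding a large defocusing quintic term, the same holds for every $\la>10/9$. In 2D the number $10/9$ is optimal for the space-time bound.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the long-time behaviour of large solutions to
\begin{equation}\label{eq}
\partial_t^2u-\Delta u+u=f(u):=u^2-\la u^3-\nu u^5,\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),
\end{equation}
where $u:\R\times\R^d\to\R$, $d=2,3,4$ and $\nu\ge0$, with $\nu=0$ if $d=4$. The main case is $\nu=0$. Up to scaling, it is the equation $\Box u+m^2u+\alpha u^2+gu^3=0$ of a scalar field near a minimum of a quartic potential, with $\la=gm^2/\alpha^2$. The conserved energy is
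\[
E=\int_{\R^d}\tfrac12u_t^2+\tfrac12|\nabla u|^2+\cV(u)\,dx,\qquad \cV(u)=\tfrac12u^2-\tfrac13u^3+\tfrac\la4u^4+\tfrac\nu6u^6 .
\]

Let us begin with what is known for data of arbitrary size. Scattering for the defocusing cubic equation in 3D goes back to Morawetz and Strauss \cite{MS}. In the energy space, defocusing powers between the mass-critical and the energy-critical ones were treated in \cite{Bre,GV,N1}, the energy-critical power in \cite{N2}, and the mass-critical power in \cite{KSV,CGM}. The last two papers rely on Dodson's theorems for NLS, such as \cite{Dod}. All of these results use a Morawetz or virial estimate, and hence the repulsivity condition
\begin{equation}\label{rep}
G(u):=u\cV'(u)-2\cV(u)\ge0 .
\end{equation}
See \cite{N3} for weak forms of repulsivity, and \cite[Section 5]{MZ} for the problem of scattering without it. For a smooth nonlinearity, \eqref{rep} forces $f''(0)=0$. For \eqref{eq},
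\[
G(u)=-\tfrac13u^3+\tfrac\la2u^4+\tfrac{2\nu}3u^6
\]
is negative for small $u>0$, whatever $\la$ and $\nu$ are.

When a quadratic term is present, the known results restrict the size of the data. Small, smooth and localized solutions were studied in \cite{Kla,Sha,OTT}. Schottdorf \cite{Sch} removed the weights by using the spaces $U^2$ and $V^2$. Guo and Shen \cite{GS} proved scattering for $f=u^2$ with radial data, for small energy in 3D and below the ground state in 4D. They also raised the large data problem for a quadratic equation with a cubic perturbation, namely the $\phi^4$ model, which is \eqref{eq} with $\la=2/9$ and $\nu=0$.

Our main result removes every restriction on the data for a range of couplings.

\begin{thm}\label{thm1}
Let $d=2,3,4$, and assume one of the following:
\begin{enumerate}[label=(\roman*)]
\item $\la\ge3$;
\item $d\le3$, $\la>10/9$ and $\nu\ge\nu_0(\la)$, where $\nu_0(\la)$ is a sufficiently large constant.
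\end{enumerate}
Then for every $(u_0,u_1)\in H^1\times L^2$ the solution to \eqref{eq} is global, and
\begin{equation}\label{bound}
\|u\|_{L^3_tL^6_x(\R\times\R^d)}\le C(E)
\end{equation}
for a nondecreasing function $C$. Moreover, there are $U_\pm\in H^1$ with
\[
\big\|u-i\jb D^{-1}\partial_tu-e^{it\jb D}U_\pm\big\|_{H^1}\to0,\qquad t\to\pm\infty .
\]
\end{thm}

\begin{rem}\quad

(a) To our knowledge, this is the first theorem giving scattering of all finite energy solutions for a Klein-Gordon equation with a quadratic term. That term is mass-subcritical in 2D and 3D.

(b) Part (i) applies, for example, to every finite energy perturbation of the constant solution of $\Box\phi+m^2\phi+\phi^3=h$ when $0<|h|\le m^3/5$.
\end{rem}

Some lower bound on $\la$ is necessary, and in 2D the one in (ii) cannot be lowered. Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$ on $\R^2$.

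\begin{thm}\label{thm2}
Let $d=2$, $\la<10/9$ and $\nu\ge0$. There are solutions $u_n$ to \eqref{eq} on intervals $[0,T_n]$, with initial data bounded in $H^1\times L^2$, such that
\[
E(u_n)\to\frac{6}{10-9\la}\|Q\|_2^2,\qquad \|u_n\|_{L^3_tL^6_x([0,T_n]\times\R^2)}\to\infty .
\]
In particular, \eqref{bound} fails.
\end{thm}

\begin{rem}\quad

(a) The number $10/9$ is classical. It is where the frequency shift of the oscillator $\ddot u+u=f(u)$ changes sign, and with it the cubic coefficient of the limiting NLS; see for instance \cite{FFHL}. Theorem \ref{thm2} is proved by embedding an NLS soliton, in the spirit of \cite{N4}.

(b) We do not solve the problem for the $\phi^4$ model, nor for $10/9\le\la<3$ with $\nu=0$. The $\phi^4$ model has very long-lived localized oscillations \cite{SK,CoGM}, so we do not expect a Morawetz estimate for it. In 3D and 4D, Proposition \ref{reduction} below reduces its large data problem to an averaged decay of $\|u(t)\|_4$. In 2D, Theorem \ref{thm2} shows that \eqref{bound} is false for it.
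\end{rem}

The new idea is the treatment of the term $u^3$ in the Morawetz identity. Along a timelike ray, with proper time $\rho$, the solution is a forced harmonic oscillator. Hence $u(\rho+\frac\pi2)+u(\rho-\frac\pi2)$ is an average of the forcing against a positive kernel. Since $a^3+b^3$ is divisible by $a+b$ with nonnegative quotient, the mean of $u^3$ turns into quartic terms and gradient terms. This is a normal form in physical space. It loses no derivatives and can be truncated at large amplitude, so it needs no smallness.

The other tools come from earlier work. Morawetz weights that are homogeneous in $(t,x)$ are due to Nakanishi \cite{N1}, and averaging the stress-energy tensor over scales is familiar from wave maps \cite{ST}. The quadratic estimates follow \cite{Sch}. Comparison with a critical pure power equation is an idea of \cite{TVZ}, and the induction on energy follows \cite{Bou,KM}.

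\medskip
\noindent{\bf Notations}

$\bullet$ $\jb D=(1-\Delta)^{1/2}$, $K(t)=e^{it\jb D}$ and $\Box=\partial_t^2-\Delta$.

$\bullet$ $P_N$, $N=1,2,4,\dots$, are the inhomogeneous Littlewood-Paley operators.

$\bullet$ To a real function $u$ we associate $U=u-i\jb D^{-1}\partial_tu$. In general $u,v,w,\phi$ are the real parts of $U,V,W,\Phi$.

$\bullet$ $L^qL^p=L^q_tL^p_x$. We set $S=L^3L^6\cap L^5L^{10}$ if $d\le3$, and $S=L^3L^6$ if $d=4$.

$\bullet$ $\sigma=5/6$ if $d=2$, and $\sigma=1$ if $d=3,4$.

$\bullet$ Constants may depend on $d,\la,\nu$, unless we say otherwise.

\section{Perturbed Strichartz estimates}

In this section we allow $f(u)=\kappa u^2-\la u^3-\nu u^5$ with any real coefficients ($\nu=0$ if $d=4$). On an interval $I\ni t_0$ the equation reads
\[
U=K(t-t_0)U(t_0)+\I f(u),\qquad \I g(t):=-i\int_{t_0}^tK(t-s)\jb D^{-1}g(s)\,ds .
\]
A solution is required to satisfy $U\in C(I;H^1)$, and $u\in S$ on compact subintervals. Then $f(u)\in L^1_{loc}L^2$. The standard Strichartz theory (see \cite{IMN,KSV}) gives local existence, uniqueness and the conservation laws. A solution continues past a finite time if its norms in $S$ and $L^\infty L^2$ stay bounded up to that time.

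\subsection{Function spaces}
For a right-continuous $F:I\to L^2$, put
\begin{gather*}
\var_I(F)^2=\sup_{t_0<\dots<t_k\text{ in }I}\ \sum_j\|K(-t_j)F(t_j)-K(-t_{j-1})F(t_{j-1})\|_2^2,\\
\|F\|_{\Vt(I)}=\sup_I\|F\|_2+\var_I(F),\qquad \|U\|_{X^s(I)}^2=\sum_NN^{2s}\|P_NU\|_{\Vt(I)}^2 .
\end{gather*}
Functions on $I$ are extended by zero. It is enough to prove the estimates below for compact $I$. If $\|U\|_{X^1(\R)}<\infty$, then $K(-t)U(t)$ converges in $H^1$ as $t\to\pm\infty$.

Every Strichartz estimate with time exponent $q>2$ extends from free waves to $\Vt$ \cite[Section 2]{HHK}. Thus, if $F$ has frequency $\lsm N$,
\begin{equation}\label{str}
\|F\|_{L^qL^p}\lsm N^{\frac{d+2}{dq}}\|F\|_{\Vt},\qquad \tfrac2q+\tfrac dp=\tfrac d2,\quad q>2 .
\end{equation}
Using Bernstein's inequality, and the usual $H^1$ estimates of wave type for the energy-critical norms, we get the first of the bounds
\begin{equation}\label{str2}
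\|U\|_S\lsm\|U\|_{X^\sigma},\qquad \|\I g\|_{X^1}\lsm\|g\|_{L^1L^2}.
\end{equation}
The second is Minkowski's inequality. By $\ell^2$ duality in the definition of $\var_I$,
\begin{equation}\label{dual}
\|P_N\I g\|_{\Vt(I)}\lsm N^{-1}\sup_F\Big|\int_I\!\int g\ol F\,dx\,dt\Big|,
\end{equation}
where $F$ has frequency $\sim N$ (or $\lsm1$ if $N=1$) and $\|F\|_{\Vt(I)}\le1$.

Fix $\varphi$ with $\hat\varphi\in C_c^\infty(-1,1)$ and $\int\varphi=1$. For $\Lambda>0$, set
\[
F^l(t)=\int\Lambda\varphi(\Lambda\tau)K(\tau)F(t-\tau)\,d\tau,\qquad F^h=F-F^l .
\]
By \cite[Section 2]{HHK},
\begin{equation}\label{mod}
\|F^l\|_{\Vt}\lsm\|F\|_{\Vt},\qquad \|F^h\|_{L^2_{t,x}}\lsm\Lambda^{-1/2}\|F\|_{\Vt}.
\end{equation}
On functions of frequency $\lsm N$, the map $F\mapsto F^l$ is bounded on every $L^p_{t,x}$, with a constant depending on $N$ and $\Lambda$. Indeed, the kernel of $K(\tau)P_{\le N}$ grows polynomially in $L^1$.

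If $\xi_1+\xi_2+\xi_3=0$, then $|\jb{\xi_1}\pm\jb{\xi_2}\pm\jb{\xi_3}|\gtrsim(\min_j\jb{\xi_j})^{-1}$; see \cite{Sch,GS}. Suppose that one of $F_1,F_2,F_3$ has frequency $\lsm L$, and take $\Lambda=c/L$ with $c$ small. Then $\iint F_1^lF_2^lF_3^l=0$, so
\begin{equation}\label{nonres}
\iint F_1F_2F_3=\iint F_1^hF_2F_3+F_1^lF_2^hF_3+F_1^lF_2^lF_3^h .
\end{equation}
In such trilinear expressions, any factor may be replaced by its conjugate.

\subsection{The quadratic term}

\begin{lem}\label{quad}
For $\sigma\le s\le1$,
\begin{align}
\|\I(uw)\|_{X^s}&\lsm\|U\|_{X^s}\|W\|_{X^\sigma}+\|U\|_{X^\sigma}\|W\|_{X^s},\label{q1}\\
\|\I(wP_{>N}u)\|_{X^\sigma}&\lsm N^{-1/9}\|U\|_{X^1}\|W\|_{X^\sigma}.\label{q2}
\end{align}
\end{lem}

\begin{proof}
Let $F_1,F_2,F_3$ have dyadic frequencies and $\Vt$ norms at most $1$. Let $L$ and $H$ be the smallest and the largest frequency. We claim that
\[
\Big|\iint F_1F_2F_3\Big|\lsm\begin{cases}L^{1/2}H,&d=2,\\ LH^{7/8},&d=3,4.\end{cases}
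\]
For $d=2,3$ use \eqref{nonres}, and put the factor $F_j^h$ in $L^2_{t,x}$ at the cost $L^{1/2}$. If $d=2$, put the other two factors in $L^4_{t,x}$. If $d=3$, put them in $L^4L^3$ at the cost $H^{5/6}$, and apply Bernstein's inequality to the factor of lowest frequency at the cost $L^{1/2}$. If $d=4$, use \eqref{str} directly, with $q=12/5$ for the lowest frequency and $q=24/7$ for the others. This gives $L^{5/8}H^{7/8}$.

Now apply \eqref{dual}. The two largest frequencies are comparable. If $d=3,4$, the product of the two input frequencies is $\gtrsim LH$, so each triple contributes $H^{-1/8}\|U\|_{X^1}\|W\|_{X^1}$. Summing gives both estimates.

Let $d=2$. If the output has the lowest frequency, the triple contributes the factor $L^{s-1/2}H^{1-s-\sigma}\le H^{-1/3}$, which is summable. Otherwise it contributes $H^sL^{1/2}$ times the $\Vt$ norms of the two inputs. We sum in $L$ using $\sigma>1/2$, and square-sum in $H$. This proves \eqref{q1}, and \eqref{q2} follows because $\sigma=5/6$.
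\end{proof}

\begin{lem}\label{free}
Let $\Theta$ be a free wave $K(t)\Theta_0$ of frequency $\lsm N$, with $\|\Theta_0\|_{H^1}\le M$. Put $\eta=\|\Theta\|_{L^4(I\times\R^d)}$. For $\sigma\le s\le1$,
\[
\|\I(w\re\Theta)\|_{X^s(I)}\lsm_{N,M}\eta^{\frac12}\|W\|_{X^s(I)},\qquad
\Big|\int_I\!\int\Theta w^2\Big|\lsm_{N,M}\eta^{\frac12}\|W\|_{X^\sigma(I)}^2 .
\]
\end{lem}

\begin{proof}
Constants depend on $N$ and $M$, and $\eta\lsm1$. Let $F_2,F_3$ have frequencies $N_2,N_3$ and $\Vt(I)$ norms at most $1$. The integral $\iint\Theta F_2F_3$ vanishes unless $N_2\sim N_3$. By \eqref{dual}, it suffices to bound it by $\eta^{1/2}(N_2N_3)^{1/2}$.

Use \eqref{nonres} with $F_1=1_I\Theta$ and $\Lambda=c/N$. Here $F_1^l=\beta(t)\Theta$, where $\beta=1_I*\Lambda\varphi(\Lambda\cdot)$, and $\|F_1^l\|_{L^4_{t,x}}+\|F_1^h\|_{L^4_{t,x}}\lsm\eta$. The last two terms of \eqref{nonres} are estimated in
\[
L^4L^{2d}\times L^2L^2\times L^4L^{\frac{2d}{d-1}},
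\]
by Bernstein's inequality, \eqref{mod} and \eqref{str}.

For the first term put $a(t)=\|F_1^h(t)\|_\infty$. Since $1_I-\beta$ decays rapidly away from the endpoints of $I$, we have $\int a^{4/7}\lsm1$. Hence $\int a\le(\int a^4)^{1/8}(\int a^{4/7})^{7/8}\lsm\eta^{1/2}$. We put $F_2$ and $F_3$ in $L^\infty L^2$.
\end{proof}

From now on, $U$ and $\wt U$ denote continuous $H^1$-valued functions whose image under $\partial_t-i\jb D$ lies in $L^1_{loc}H^1$. Their $X^s$ norms on compact intervals are then finite, and continuous in the endpoints.

\begin{lem}\label{split}
Suppose $\sup_I\|U\|_{H^1}\le M$ and $\|U\|_{X^\sigma(I)}\le A$, and let $\de>0$. Then $I$ splits into at most $C(A,M,\de)$ intervals $J$ such that, for all $W$,
\[
\|u\|_{S(J)}\le\de,\qquad\|\I(uw)\|_{X^\sigma(J)}\le\de\|W\|_{X^\sigma(J)} .
\]
If $d=2$, we can also arrange that $\|\I(u^2)\|_{X^1(J')}\le\de(\|U\|_{X^1(J')}+M)$ for every compact $J'\subset J$.
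\end{lem}

\begin{proof}
The quantity $\sum_NN^{2\sigma}\var_J(P_NU)^2$ is superadditive in $J$ and continuous in its endpoints. Given $\de'>0$, we can therefore split $I$ into at most $1+A^2/\de'^2$ intervals on which $U$ differs from the free wave $\Theta=K(t-t_J)U(t_J)$, $t_J\in J$, by $O(\de')$ in $X^\sigma$. The difference is handled by \eqref{q1}. The part $P_{>N}\Theta$ is handled by \eqref{q2}, with $N$ large. Since $\|\Theta\|_{L^4_{t,x}}\lsm M$, a further splitting makes $\|P_{\le N}\Theta\|_{L^4_{t,x}}$ and $\|u\|_S$ as small as we wish, and Lemma \ref{free} applies.

If $d=2$, then $W=U-P_{\le N}\Theta$ is $O(\de'+N^{-1/6}M)$ in $X^\sigma$. Write $u^2=(u+w)\re P_{\le N}\Theta+w^2$, and use Lemma \ref{free} and \eqref{q1} with $s=1$.
\end{proof}

\begin{prop}\label{pert}
Suppose that on $I\ni t_0$,
\[
\wt U=K(t-t_0)\wt U(t_0)+\I f(\wt u)+\cE,\qquad\sup_I\|\wt U\|_{H^1}\le M,\qquad\|\wt U\|_{X^\sigma(I)}\le A .
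\]
There is $\ep_0(A,M)>0$ with the following property. If $U_0\in H^1$ and
\[
\|U_0-\wt U(t_0)\|_{H^\sigma}+\|\cE\|_{X^\sigma(I)}\le\ep\le\ep_0,
\]
then the solution with $U(t_0)=U_0$ exists on $I$, and $\|U-\wt U\|_{X^\sigma(I)}\le C(A,M)\ep$.
\end{prop}

\begin{proof}
By time reversal, assume that $t_0$ is the left endpoint of $I$. Apply Lemma \ref{split} to $\wt U$ with a small $\de$, and put $W=U-\wt U$. On a subinterval $J$ with left endpoint $t_J$, and as long as $\|W\|_{X^\sigma}\le1$, estimates \eqref{str2} and \eqref{q1} give
\[
\|W\|_{X^\sigma(J)}\lsm\|W(t_J)\|_{H^\sigma}+\ep+\de\|W\|_{X^\sigma(J)}+\|W\|_{X^\sigma(J)}^2 .
\]
By continuity, $\|W\|_{X^\sigma(J)}\lsm\|W(t_J)\|_{H^\sigma}+\ep$, and $U$ exists on $J$. Now iterate.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
Put $c_0=\frac56-\frac34\la>0$ and $a(x)=\ep c_0^{-1/2}Q(\ep x)$, so that $-\Delta a+\ep^2a=c_0a^3$. With $\theta=t\sqrt{1-\ep^2}$, let
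\[
v=a\cos\theta,\qquad\wt u=v+a^2\big(\tfrac12-\tfrac16\cos2\theta\big)+\big(\tfrac1{48}+\tfrac\la{32}\big)a^3\cos3\theta .
\]
Both $(\Box+1)\wt u$ and $f(\wt u)$ are equal to
\[
v^2+c_0a^3\cos\theta-\big(\tfrac16+\tfrac\la4\big)a^3\cos3\theta
\]
up to $O(\ep^4)$ times an exponentially decaying function of $\ep x$. Fix $T\ge1$ and work on $[0,T\ep^{-2}]$. The error is then $O(T\ep)$ in $L^1L^2$. Since $\|a^3\|_{L^1L^2}\lsm T$, we have $\|V\|_{X^1}\lsm T$, and so $\|\wt U\|_{X^1}\lsm T^2$ by \eqref{q1}.

By Proposition \ref{pert}, the solution with the same data as $\wt u$ satisfies $\|u-\wt u\|_S\to0$ as $\ep\to0$. For small $\ep$ we have $\|\wt u\|_{L^3L^6}^3\sim T$. The energy tends to $\|Q\|_2^2/(2c_0)$. A diagonal argument with $T\to\infty$ finishes the proof.\qed

\section{Virial/Morawetz estimate}

Throughout this section, (i) or (ii) of Theorem \ref{thm1} holds and $u$ is a global solution. Since $\la>1$,
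\begin{equation}\label{coer}
\cV(u)\sim u\cV'(u)\sim u^2+u^4+\nu u^6,\qquad G(u)\ge-Cu^2 .
\end{equation}
For $F\in L^\infty_tL^1_x$ we define the logarithmic mean
\[
\M[F]=\frac1{\log T}\int_1^T\!\!\int_{\R^d}F\,\frac{dx\,dt}t .
\]
The symbol $o(1)$ refers to $T\to\infty$. Our aim is the following decay.

\begin{prop}\label{decay}
We have $\M[u^4]=o(1)$.
\end{prop}

\subsection{Averaging over half a period}
Put $y=x/t$ and $Z=\nabla u+yu_t$. For $|y|<1$, let $\gamma=(1-|y|^2)^{-1/2}$ and write $(t,x)=\rho\eta$, with $\rho=t/\gamma$ and $\eta$ in the unit hyperboloid $\HH^d$. In these coordinates $dx\,dt=\rho^dd\rho\,d\eta$, and
\begin{equation}\label{hyp}
\partial_\rho^2u+u=f(u)+\rho^{-2}\Delta_{\HH}u-\tfrac d\rho\partial_\rho u .
\end{equation}
Let $\nabla'=\rho^{-1}\nabla_{\HH}$. From $\partial_\rho u=\gamma(u_t+y\cdot\nabla u)$ and $(\partial_\rho u)^2-|\nabla'u|^2=u_t^2-|\nabla u|^2$ we find
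\begin{equation}\label{grad}
|\nabla'u|^2=|Z|^2+\gamma^2(y\cdot Z)^2 .
\end{equation}

Fix $0\le\omega\in C_c^\infty(\{|y|<1\})$, and define
\[
\M_\omega[F]=\frac1{\log T}\int_{10}^T\!\!\int_{\HH^d}F\,\frac\omega\gamma\,\rho^{d-1}d\eta\,d\rho .
\]
On the support of $\omega$ we have $t\sim\rho$. Hence $\M_\omega[F]=\M[\omega(y)F]+o(1)$ for $F\in L^\infty L^1$.

We write $F_s(\rho,\eta)=F(\rho+s,\eta)$ for $|s|\le\pi$. If $F$ is dominated on the support of $\omega$ by finitely many such shifts of functions in $L^\infty L^1$, then
\begin{equation}\label{shift}
\M_\omega[\rho^{-1}|F|]=o(1),\qquad\M_\omega[F_s]=\M_\omega[F]+o(1).
\end{equation}
The first relation holds because $\int^\infty dt/t^2<\infty$. For the second, note that $(\rho-s)^{d-1}=\rho^{d-1}(1+O(\rho^{-1}))$, and that the ends of the range of integration contribute $O(1/\log T)$. Here and below, the $o(1)$ terms are uniform in the shifts.

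\begin{lem}\label{avg}
Let $k$ be a Lipschitz function supported in $[-\pi,\pi]$, such that $k''+k$ is a finite sum $\sum_jc_j\de_{\tau_j}$. Let $q=q(u_{s_1},\dots,u_{s_m})$, where the function $q$ is bounded, vanishes at $0$, and has Lipschitz constant $\ell_i$ in its $i$-th variable. Then
\[
\Big|\sum_jc_j\M_\omega[qu_{\tau_j}]-\int k(s)\M_\omega[qf(u_s)]\,ds\Big|\le\|k\|_1\Big(\sum_i\ell_i\Big)\M_\omega[|\nabla'u|^2]+o(1).
\]
\end{lem}

\begin{proof}
We have $\sum_jc_ju_{\tau_j}=\int k(s)(\partial_\rho^2u+u)_s\,ds$. Insert \eqref{hyp}, multiply by $q\omega\gamma^{-1}\rho^{d-1}$, and integrate over $10\le\rho\le T$. This is legitimate because $q$ is bounded, $\nabla_\HH q\in L^2_{loc}$, and we integrate by parts only in $\eta$.

The term with $\partial_\rho u$, and the term in which $\nabla_\HH$ falls on $\omega/\gamma$, carry an extra factor $\rho^{-1}$. They are $o(1)$ by \eqref{shift}, since $|q|\lsm\sum_i|u_{s_i}|$. Up to $o(1)$, the remaining gradient term is at most
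\[
\int|k(s)|\sum_i\ell_i\,\M_\omega\big[|\nabla'u|_{s_i}|\nabla'u|_s\big]\,ds .
\]
We conclude by the Cauchy-Schwarz inequality and \eqref{shift}.
\end{proof}

The next lemma takes the place of the repulsivity condition.

\begin{lem}\label{pos}
There is $c>0$, independent of $u$ and $\omega$, such that
\[
\M_\omega\big[|\nabla'u|^2+\tfrac d2G(u)\big]\ge c\,\M_\omega[u^4]-o(1).
\]
\end{lem}

\begin{proof}
We omit the $o(1)$ terms. For $0<r\le1$, let $\psi(z)=\min(z^2,r^2)$ and $\Psi(z)=\int_0^z\psi$. With $u_\pm=u_{\pm\pi/2}$, put
\[
q=\int_0^1\psi\big(\theta u_+-(1-\theta)u_-\big)\,d\theta .
\]
Since $\Psi$ is odd, $q(u_++u_-)=\Psi(u_+)+\Psi(u_-)$. The Lipschitz constant of $q$ in each variable is at most $r$. By convexity,
\begin{equation}\label{qb}
0\le q\le r^2,\qquad q^j\le\tfrac12\big(u_+^{2j}+u_-^{2j}\big)\quad(j\ge1).
\end{equation}
In particular, Young's inequality gives, for $z\in\R$,
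\begin{equation}\label{young}
q|z|^3\le r\big(\tfrac14q^2+\tfrac34z^4\big),\qquad q|z|^5\le r\big(\tfrac16q^3+\tfrac56z^6\big).
\end{equation}
Apply Lemma \ref{avg} with $k=1_{|s|\le\pi/2}\cos s$, for which $k''+k=\de_{\pi/2}+\de_{-\pi/2}$ and $\int k=2$. Using \eqref{shift}, \eqref{qb} and \eqref{young} for the quintic term, we obtain
\begin{equation}\label{key}
\M_\omega[\Psi(u)]\le\frac12\int_{-\pi/2}^{\pi/2}\cos s\;\M_\omega\big[q(u_s^2-\la u_s^3)\big]ds+\M_\omega\big[\nu ru^6+2r|\nabla'u|^2\big].
\end{equation}

\emph{Case (i).} Take $r=2/(5\la)$. By \eqref{young} and the inequality $qa\le\frac12q^2+\frac12a^2$,
\[
q(z^2-\la z^3)\le\tfrac35q^2+b(z)z^4,\qquad b(z)=\begin{cases}\frac45,&z<0,\\ \frac12(1-\la z)_+^2,&z\ge0.\end{cases}
\]
Thus the integral term in \eqref{key} is at most $\M_\omega[(\frac35+b(u))u^4]$. Consequently
\[
\M_\omega\big[|\nabla'u|^2+\tfrac d2G(u)\big]\ge(1-dr)\M_\omega[|\nabla'u|^2]+\tfrac d2\M_\omega\big[h(u)+\nu(\tfrac23-r)u^6\big],
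\]
where
\[
h(z)=\big(\tfrac\la2-\tfrac35-b(z)\big)z^4-\big(\tfrac13z^3-\Psi(z)\big).
\]
Here $r\le2/15$ and $dr<1$, so it suffices to show that $h(z)\ge z^4/25$.

If $z\le r$, then $\frac13z^3-\Psi(z)\le0$ and $b\le\frac45$. Hence $h\ge(\frac32-\frac75)z^4$.

If $z>r$, then $b\le0.18$. With $p=r/z\in(0,1)$,
\[
\tfrac13z^3-\Psi(z)=\tfrac13(z-r)^2(z+2r)=\frac{z^4}{3r}\,p(1-p)^2(1+2p).
\]
The polynomial $p(1-p)^2(1+2p)$ has derivative $(1-p)(1+p-8p^2)$. Its maximum on $[0,1]$ is attained at $p=(1+\sqrt{33})/16$, and is less than $0.27$. Hence
\[
h\ge(0.5\la-0.78-0.225\la)z^4\ge0.045z^4 .
\]

\emph{Case (ii).} In this part, constants depend only on $\la$. Put
\[
\cE=r\,\M_\omega[|\nabla'u|^2+u^4]+(r^{-3}+\nu r)\M_\omega[u^6].
\]
We have $|\frac13u^3-\Psi(u)|\le r^{-3}u^6$ and $q\le q_0:=\frac13(u_+^2-u_+u_-+u_-^2)$. So \eqref{key} and \eqref{young} give
\begin{equation}\label{key2}
\tfrac13\M_\omega[u^3]\le\frac12\int_{-\pi/2}^{\pi/2}\cos s\;\M_\omega[q_0u_s^2]\,ds+O(\cE).
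\end{equation}
We claim that for all $|s_i|,|\tau|\le\pi$,
\begin{equation}\label{repl}
\M_\omega\big[u_{s_1}u_{s_2}u_{s_3}(u_\tau-u\cos\tau-u_+\sin\tau)\big]=O(\cE).
\end{equation}
Let $w$ denote the largest absolute value of the finitely many shifts of $u$ occurring in a given term. Replace each $u_{s_i}$ by $\max(-r,\min(r,u_{s_i}))$, and call the product $\wt q$. This changes the integrand by $O(w^41_{w>r})=O(r^{-2}w^6)$. Now apply Lemma \ref{avg} to $\wt q$, with
\[
k(s)=1_{s>\tau}\sin(s-\tau)-1_{s>0}\cos\tau\sin s-1_{s>\pi/2}\sin\tau\sin(s-\tfrac\pi2).
\]
This function is supported in $[-\pi,\pi]$, and $k''+k=\de_\tau-\cos\tau\,\de_0-\sin\tau\,\de_{\pi/2}$. Since $\ell_i\le r^2$ and $|\wt qf(u_s)|\lsm rw^4+\nu rw^6$, we get \eqref{repl}.

Let $|s_i|,|\theta|\le\pi/2$. By \eqref{shift}, and by \eqref{repl} applied to one factor at a time,
\[
\M_\omega\Big[\prod_{i=1}^4u_{s_i}\Big]=\M_\omega\Big[\prod_{i=1}^4\big(u\cos(s_i+\theta)+u_+\sin(s_i+\theta)\big)\Big]+O(\cE).
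\]
The product on the right has period $\pi$ in $\theta$. Averaging over $\theta$, we find
\[
\M_\omega\Big[\prod_{i=1}^4u_{s_i}\Big]=\frac\mu\pi\int_0^\pi\prod_{i=1}^4\cos(s_i+\theta)\,d\theta+O(\cE),\qquad\mu:=\M_\omega[(u^2+u_+^2)^2].
\]
In particular,
\[
\M_\omega[u^4]=\tfrac38\mu+O(\cE),\qquad\M_\omega[q_0u_s^2]=\big(\tfrac14-\tfrac18\cos2s\big)\mu+O(\cE).
\]
The right side of \eqref{key2} is therefore $\frac5{24}\mu+O(\cE)=\frac59\M_\omega[u^4]+O(\cE)$. It follows that
\[
\M_\omega\big[|\nabla'u|^2+\tfrac d2G(u)\big]\ge\M_\omega\big[|\nabla'u|^2+\tfrac d4(\la-\tfrac{10}9)u^4+\tfrac d3\nu u^6\big]-C\cE .
\]
Choose $r$ small depending on $\la$, and then $\nu_0$ large compared with $r^{-3}$.
\end{proof}

\subsection{Proof of Proposition \ref{decay}}
Let $e$ be the energy density. By finite speed of propagation,
\[
\int_{|x|>R+t}e(t)\,dx\le\int_{|x|>R}e(0)\,dx .
\]
Take any sequence $T\to\infty$. Let $F$ be one of the finitely many monomials $\partial_\alpha u\,\partial_\beta u$, $u^2$, $u^3$, $u^4$, $\nu u^6$. By \eqref{coer} we have $|F|\lsm e$. After passing to a subsequence, there is thus a finite signed measure $\ol F$ on $\{|y|\le1\}$ such that
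\[
\M[\omega(x/t)F]\to\int\omega\,d\ol F\qquad\text{for all bounded continuous }\omega .
\]
We extend the bar to linear combinations whose coefficients are continuous in $y$. It preserves pointwise inequalities. We have to show that $\ol{u^4}=0$. Write $\zeta=|y|^2$.

\emph{Step 1: two identities.} Multiply
\[
\partial_t(uu_t)-\operatorname{div}(u\nabla u)=u_t^2-|\nabla u|^2-u\cV'(u)
\]
by $\omega(x/t)/t$, with $\omega\in C_c^\infty(\R^d)$, and integrate. The derivatives of this weight are $O(t^{-2})$, so
\begin{equation}\label{idA}
\ol{u\cV'(u)}=\ol{u_t^2-|\nabla u|^2}=\ol{(1-\zeta)u_t^2+2u_t\,y\cdot Z-|Z|^2}.
\end{equation}
In particular, $\mathcal L=\frac12(u_t^2-|\nabla u|^2)-\cV(u)$ satisfies $\ol{\mathcal L}=\frac12\ol G$.

Next, put $j=-u_t\nabla u$. We have $e=u_t^2-\mathcal L$, and the conservation laws
\[
\partial_te+\operatorname{div}j=0,\qquad\partial_tj_k+\sum_l\partial_l(\partial_ku\,\partial_lu+\de_{kl}\mathcal L)=0 .
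\]
Let $g(y)=\frac12\int_0^{|y|^2}\beta$ with $\beta\in C_c^\infty(\R)$, and $a(t,x)=tg(x/t)$. Then $\nabla_{t,x}a$ is bounded, and
\[
\frac d{dt}\int(a_te+\nabla a\cdot j)\,dx=\frac1t\int\sum_{k,l}\partial_k\partial_lg(y)\big[Z_kZ_l+(\de_{kl}-y_ky_l)\mathcal L\big]dx .
\]
The quantity differentiated on the left is $O(E)$. Integrating in $t$ and dividing by $\log T$, we get
\begin{equation}\label{idB}
\int\beta(\zeta)\,d\Big(\ol{|Z|^2}+\tfrac{d-\zeta}2\ol G\Big)+\int\beta'(\zeta)\,d\Big(2\ol{(y\cdot Z)^2}+\zeta(1-\zeta)\ol G\Big)=0 .
\end{equation}
By one-sided mollification and dominated convergence, \eqref{idB} also holds for continuous, piecewise smooth $\beta$, with $\beta'$ the left derivative.

\emph{Step 2: near the light cone.} Let $0<\de<1$, $A=\{1-\de<\zeta\le1\}$ and $m=\ol{u\cV'(u)}(A)$. Take $\beta=(\zeta-1+\de)_+$ in \eqref{idB}. On $A$, both $\beta$ and $\zeta(1-\zeta)$ lie in $[0,\de]$. By \eqref{coer} we obtain $\ol{(y\cdot Z)^2}(A)\lsm\de m$. Then \eqref{idA} and the Cauchy-Schwarz inequality give $m\lsm\de E+(\de Em)^{1/2}$. Hence
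\begin{equation}\label{cone}
\ol{u^2+u^4}(A)\lsm m\lsm\de E .
\end{equation}

\emph{Step 3: inside the cone.} Take $\beta=(1-\min(\zeta,1-\de))^{-1/2}$. Off $A$ we have $\beta=\gamma$ and $\beta'=\gamma^3/2$. On $A$ we have $\beta=\de^{-1/2}$ and $\beta'=0$. By \eqref{idB}, \eqref{grad} and \eqref{cone},
\[
\int_{\zeta\le1-\de}\gamma\,d\Big(\ol{|\nabla'u|^2}+\tfrac d2\ol G\Big)=-\de^{-1/2}\int_Ad\Big(\ol{|Z|^2}+\tfrac{d-\zeta}2\ol G\Big)\lsm\de^{1/2}E .
\]
Lemma \ref{pos} says that $\ol{|\nabla'u|^2}+\frac d2\ol G\ge c\,\ol{u^4}$ as measures on the open unit ball. Together with \eqref{cone}, this shows that $\ol{u^4}$ has total mass $O(\de^{1/2}E)$. Let $\de\to0$.\qed

\section{Large data scattering}

In this section we only assume that
\begin{equation}\label{ass}
\la>10/9\ \text{ if }d=2,\qquad\la\ge2/9\ \text{ if }d=3,4 .
\end{equation}
Then $\cV\ge\frac1{18}u^2(u-3)^2$. If $d=2$ we have $u^2\lsm\cV(u)$, and if $d=3,4$ we have $u^2\lsm\cV(u)+|u|^{2d/(d-2)}$. So solutions of energy at most $E$ satisfy $\|U(t)\|_{H^1}\le M=M(E)$, where $M(E)\to0$ as $E\to0$.

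We shall compare \eqref{eq} with
\begin{equation}\label{comp}
(\Box+1)v=f_0(v),\qquad f_0(v)=\begin{cases}-(\la-\frac{10}9)v^3,&d=2,\\-\nu v^5,&d=3,\\-\la v^3,&d=4.\end{cases}
\end{equation}

\begin{thm}[\cite{KSV,Dod} for $d=2$, \cite{N2} for $d=3,4$]\label{known}
The solution of \eqref{comp} with $\|V(0)\|_{H^1}\le M$ is global. Its norm in $L^4_{t,x}$ if $d=2$, in $L^5L^{10}$ if $d=3$, and in $L^3L^6$ if $d=4$, is bounded in terms of $M$.
\end{thm}

By the Strichartz estimates, it follows that
\begin{equation}\label{B}
\|f_0(v)\|_{L^1L^2(\R)}+\|V\|_{X^1(\R)}\le B=B(M).
\end{equation}
Sobolev embedding gives $\|f(v)-f_0(v)\|_{L^\infty L^2}\le C(M)$. So Proposition \ref{pert} applies with $\wt U=V$ on intervals whose length depends only on $E$. Hence all solutions of \eqref{eq} are global.

\subsection{Solutions that are small in \texorpdfstring{$L^3$}{L3}}

\begin{prop}\label{vanish}
For every $E$ there are $\de(E)>0$ and $B_1(E)$ with the following property. If a solution of energy at most $E$ satisfies $\|U\|_{L^\infty(I;L^3)}\le\de(E)$ on an interval $I$, then $\|U\|_{X^\sigma(I)}\le B_1(E)$.
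\end{prop}

\begin{proof}
Let $B_1\gg M$ be a constant depending only on $E$, to be fixed below. If no $\de$ works, then by continuity there are solutions $U_n$ of energy at most $E$, and intervals $I_n=[0,T_n]$, with
\[
\|U_n\|_{L^\infty(I_n;L^3)}\to0,\qquad\|U_n\|_{X^\sigma(I_n)}=B_1 .
\]
All norms below are taken on $I_n$. Let $V_n$ solve \eqref{comp} with $V_n(0)=U_n(0)$.

\medskip
\emph{The cases $d=3,4$.} Fix $N$. By Bernstein's inequality, $P_{\le N}U_n\to0$ in $L^\infty_{t,x}$. By \eqref{str} it is bounded in $L^{2(d+2)/d}_{t,x}$, so it tends to $0$ in $L^4_{t,x}$. The same is true of $(P_{\le N}U_n)^l$, with $\Lambda=c/N$.

We estimate $\I((P_{\le N}u_n)^2)$ by \eqref{dual} and \eqref{nonres}. Put the factor $F_j^h$ in $L^2_{t,x}$ and the other two in $L^4_{t,x}$. At least one of these two comes from $U_n$, so the result tends to $0$. Together with \eqref{q2}, this gives $\I(u_n^2)\to0$ in $X^1$.

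If $d=3$, we also have $u_n\to0$ in $L^3L^6$. Indeed, by \eqref{str} and Bernstein's inequality, $P_{>N}u_n$ is $O(N^{-1/9}B_1)$ in this space, while $P_{\le N}u_n$ is bounded in $L^{5/2}L^6$ and tends to $0$ in $L^\infty L^6$.

In both cases $\I(f(u_n)-f_0(u_n))\to0$ in $X^1$. Proposition \ref{pert}, applied to \eqref{comp} with $\wt U=U_n$, gives $\|U_n-V_n\|_{X^1}\to0$. This contradicts \eqref{B} if $B_1>B$.

\medskip
\emph{The case $d=2$.} Here the quadratic term does not disappear in the limit. It contributes $\frac{10}9v^3$.

\emph{Step 1: $K(t)U_n(0)\to0$ in $L^\infty L^4$.} By the $H^1$ bound, it suffices to show that $P_{\le N}\I f(u_n)(t_n,x_n)\to0$ for each $N$ and any $(t_n,x_n)\in I_n\times\R^2$. This number equals
\[
\int_0^{t_n}\!\!\int f(u_n)(s,x)\,\ol{\Theta(s-t_n,x-x_n)}\,dx\,ds,
\]
where $\Theta$ is a fixed free wave with Schwartz data of frequency $\lsm N$. For fixed $R$, the part $s>t_n-R$ tends to $0$, because $f(u_n)\to0$ in $L^\infty L^2$.

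The part $s<t_n-R$ is small uniformly in $n$ when $R$ is large, because $\|\Theta\|_{L^4((-\infty,-R)\times\R^2)}\to0$. For $u_n^2$ this follows from Lemma \ref{free}. The terms $u_n^3$ and $u_n^5$ are bounded in $L^{4/3}_{t,x}$, by interpolation between $L^3L^6$ and $L^\infty H^1$, so H\"older's inequality applies to them.

\emph{Step 2: $V_n\to0$ in $L^\infty L^4$.} The dispersive estimate gives
\[
\|K(t)\jb D^{-1}g\|_4\lsm|t|^{-1/2}\|g\|_{4/3}.
\]
For an interval $J$ and $a(s)=\|v_n(s)\|_4$, split at $|t-s|=R$ and optimize in $R$:
\[
\int_J|t-s|^{-\frac12}a^3\,ds\lsm\inf_{R>0}\big(R^{\frac12}\|a\|_{L^\infty(J)}^3+R^{-\frac14}\|a\|_{L^4(J)}^3\big)\lsm\|a\|_{L^4(J)}^2\|a\|_{L^\infty(J)}.
\]
By Theorem \ref{known}, $I_n$ splits into a bounded number of consecutive intervals $J_k$ on which $\|a\|_{L^4}$ is small. The numbers $z_k=\|V_n\|_{L^\infty(J_k;L^4)}$ then satisfy $z_k\le o(1)+\frac12\sum_{i\le k}z_i$, by Step 1. Hence they all tend to $0$.

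\emph{Step 3: the normal form.} We drop the index $n$. Fix $N$, and let $o(1)$ refer to $n\to\infty$. Put $V_N=V_N^+=P_{\le N}V$ and $V_N^-=\ol{V_N}$. By Step 2, $\|V_N\|_{L^\infty_{t,x}}=o(1)$. Splitting frequencies as above and using \eqref{B}, we also get $\|V\|_{L^5L^{10}}=o(1)$.

Let $T_m$ be the multilinear multiplier with symbol $m$, and let $\xi$ be the sum of the input frequencies $\xi_j$. Define
\begin{gather*}
\Omega_2=\sum_{\iota_1,\iota_2=\pm}T_{m_\iota}(V_N^{\iota_1},V_N^{\iota_2}),\qquad m_\iota=\frac1{4\jb\xi(\jb\xi-\iota_1\jb{\xi_1}-\iota_2\jb{\xi_2})},\\
\Omega_3=\sum_\pm T_{m_\pm}(V_N^\pm,V_N^\pm,V_N^\pm),\qquad m_\pm=\frac{-2}{9\jb\xi\big(\jb\xi\mp\sum_j\jb{\xi_j}\big)} .
\end{gather*}
These symbols are smooth. On frequencies $\lsm N$, the operators are therefore integrals of products of translates against $L^1$ kernels, and they obey H\"older's inequality. Thus $\Omega_2$ and $\Omega_3$ are $o(1)$ in $L^\infty H^1\cap S$. In $L^{3/2}L^3$, $\Omega_2$ is bounded and $\Omega_3$ is $o(1)$.

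Put $\wt U=V+\Omega_2+\Omega_3$ and $g_3=-\frac49\re V_N^3$. By the choice of the symbols,
\begin{equation}\label{approx}
\wt U=K(t)\wt U(0)+\I\big(f_0(v)+v_N^2+g_3\big)+o(1)\quad\text{in }X^1 .
\end{equation}
The $o(1)$ collects the terms in which one factor $V_N$ is replaced by $\jb D^{-1}P_{\le N}f_0(v)$. That factor is bounded in $L^1H^1$, and the others are $o(1)$ in $L^\infty_{t,x}$. By \eqref{approx}, \eqref{q1} and \eqref{B}, for large $n$,
\[
\|\wt U\|_{L^\infty H^1}+\|\wt U\|_{X^\sigma}\le A,
\]
where $A$ depends only on $E$, and not on $N$ or $B_1$.

Let $b=\re\Omega_2$. The bounds above give $f(\wt u)=v^2+2vb-\la v^3+o(1)$ in $L^1L^2$. Put $b_0=\frac12|V_N|^2-\frac16\re V_N^2$. Expanding both sides, one checks the identity
\[
2v_Nb_0=\tfrac{10}9v_N^3+g_3 .
\]
So, up to $o(1)$, the error $\cE$ of Proposition \ref{pert} is $\I$ applied to
\[
(v_N^2-v^2)+\tfrac{10}9(v^3-v_N^3)-2(v-v_N)b_0-2v(b-b_0).
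\]
By \eqref{q2} and the bound $\|V-V_N\|_{L^3L^6}\lsm N^{-1/3}B$, the first three terms contribute at most $C(E)N^{-1/9}$ in $X^\sigma$. In Step 4 we show that
\begin{equation}\label{bb}
\|b-b_0\|_{L^{3/2}L^3}=o(1),
\end{equation}
so that the last term is $o(1)$ in $L^1L^2$. Also $\wt U(0)-U(0)=o(1)$ in $H^1$. Choose $N$ large depending on $E$. Proposition \ref{pert} gives $\|U\|_{X^\sigma}\le A+1$ for large $n$. This is a contradiction if $B_1>A+1$.

\emph{Step 4: proof of \eqref{bb}.} The symbol of the $(\iota_1,\iota_2)$ term of $b$ is
\[
\tfrac12(m_\iota+m_{-\iota})=\frac1{4\big(\jb\xi^2-(\iota_1\jb{\xi_1}+\iota_2\jb{\xi_2})^2\big)} .
\]
Where $\iota_1\xi_1=\iota_2\xi_2$, it equals $-\frac1{12}$ if $\iota_1=\iota_2$, and $\frac14$ otherwise. These are the coefficients of $b_0$. So the symbols of $b-b_0$ vanish when the two copies of $V_N$ have the same frequency.

Write $V_N=\sum_\tau V_\tau$, using a smooth partition of unity by frequency squares of side $h$. By \eqref{str}, Duhamel's formula and Minkowski's inequality,
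\[
\sum_\tau\|V_\tau\|_{L^4_{t,x}}^2\lsm_N\big(\|V(0)\|_2+\|f_0(v)\|_{L^1L^2}\big)^2 .
\]
For two squares at distance $\le h$, the localized symbol has a kernel of $L^1$ norm $O_N(h)$. Such pairs therefore contribute $O_{N,E}(h)$ in $L^2_{t,x}$.

For each of the finitely many other pairs we use the bilinear restriction theorem (\cite{Tao}; see \cite[Theorem 1.1 and Section 2.2]{CH} for this form). It states that if $F_1,F_2$ have frequencies in fixed disjoint compact subsets of $\R^2$, then
\[
\|F_1F_2\|_{L^p_{t,x}}\lsm\|F_1\|_{\Vt}\|F_2\|_{\Vt},\qquad p>5/3 .
\]
The contribution of such a pair is thus bounded in $L^{9/5}_{t,x}$. It is $o(1)$ in $L^\infty_{t,x}$, hence also in $L^2_{t,x}$.

Letting $n\to\infty$ and then $h\to0$, we get $\|b-b_0\|_{L^2_{t,x}}=o(1)$. Since $V_N$ is bounded in $L^{5/2}L^{10}$, the function $b-b_0$ is bounded in $L^{5/4}L^5$. Interpolation gives \eqref{bb}.
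\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
In view of Proposition \ref{decay}, the theorem is a consequence of the next statement, which also applies to the $\phi^4$ model in 3D and 4D.

\begin{prop}\label{reduction}
Assume \eqref{ass}, and suppose that every solution of \eqref{eq} satisfies $\M[u^4]\to0$ as $T\to\infty$. Then the conclusion of Theorem \ref{thm1} holds.
\end{prop}

\begin{proof}
Let $\mathcal S(E)$ be the supremum of $\|U\|_{X^\sigma(\R)}$ over all solutions of energy at most $E$. By Proposition \ref{vanish} and Sobolev embedding, $\mathcal S(E)$ is finite for small $E$. Suppose that
\[
E_c=\sup\{E:\mathcal S(E)<\infty\}
\]
is finite, and put $\de=\de(E_c+1)$.

\emph{Step 1: compactness.} Let $U_n$ be solutions with
\[
\limsup E(U_n)\le E_c,\qquad\|U_n\|_{X^\sigma(\R)}\to\infty,\qquad\|U_n(0)\|_3\ge\de,
\]
where infinite $X^\sigma$ norms are allowed. We claim that, after translations in space, a subsequence of $U_n(0)$ converges in $H^1$.

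By Lions' lemma we may assume that $U_n(0)\rightharpoonup\Phi_0\ne0$ in $H^1$. Let $\Phi$ and $W_n$ be the solutions with data $\Phi_0$ and $U_n(0)-\Phi_0$. By the Brezis-Lieb lemma,
\[
E(U_n)=E(\Phi)+E(W_n)+o(1).
\]
Suppose that the convergence is not strong. Along a subsequence, both energies on the right are then below $E_c$ by a fixed amount. So $\Phi$ and $W_n$ are bounded in $X^\sigma(\R)$.

By the theorems of Rellich and Arzel\`a-Ascoli, a subsequence of $w_n$ converges in $C_{loc}(\R;L^p_{loc})$ for every $p<2d/(d-2)$, with every finite $p$ allowed if $d=2$. The limit lies in $L^\infty H^1\cap S$ and solves \eqref{eq} with zero data, so it vanishes.

Approximate $\phi$ in $S$ by functions in $C_c^\infty(\R\times\R^d)$. We find that $\phi w_n\to0$ in $L^{3/2}L^3$, in $L^{5/2}L^5$ if $d\le3$, and in $L^1([-T,T];L^2)$ for every $T$. Hence the cubic and quintic cross terms of $f(\phi+w_n)$ tend to $0$ in $L^1L^2(\R)$. By Lemma \ref{split} applied to $\Phi$, the contribution of $|t|>T$ to $\|\I(\phi w_n)\|_{X^\sigma}$ is small uniformly in $n$ when $T$ is large. Therefore
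\[
\big\|\I\big(f(\phi+w_n)-f(\phi)-f(w_n)\big)\big\|_{X^\sigma(\R)}\to0 .
\]
Proposition \ref{pert} with $\wt U=\Phi+W_n$ now bounds $\|U_n\|_{X^\sigma(\R)}$. This contradiction proves the claim.

\emph{Step 2: a minimal solution.} Take solutions $U_n$ with $E(U_n)\le E_c+1/n$ and $\|U_n\|_{X^\sigma(\R)}\to\infty$. By Proposition \ref{vanish}, we can translate in time so that $\|U_n(0)\|_3\ge\de$. By Step 1, the data converge along a subsequence, after translations. The limit is the data of a solution $\Phi$ with $E(\Phi)\le E_c$, and $\|\Phi\|_{X^\sigma(\R)}=\infty$ by Proposition \ref{pert}.

Reversing time if necessary, we have $\|\Phi\|_{X^\sigma([T,\infty))}=\infty$ for every $T$. By Proposition \ref{vanish}, the set $\{t:\|\Phi(t)\|_3\ge\de\}$ is unbounded above.

\emph{Step 3: contradiction.} Since $\M[\phi^4]\to0$, there are intervals $J_n=[a_n,a_n+n]$ with $a_n\to\infty$ and $\int_{J_n}\!\int\phi^4\to0$. For fixed $N$, the equation shows that $\partial_t^2P_{\le N}\phi$ is bounded in $L^\infty L^4$. By interpolation in time, $P_{\le N}\phi$ and $\partial_tP_{\le N}\phi$ tend to $0$ in $L^\infty(J_n;L^4)$. Together with the $H^1$ bound, this gives $\|\Phi\|_{L^\infty(J_n;L^3)}\to0$.

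For large $n$, let $t_n$ be the last time before $a_n$ at which $\|\Phi(t)\|_3\ge\de$. Then $\|\Phi(t)\|_3\le\de$ on $[t_n,t_n+n]$. By Step 1, a subsequence of $\Phi(t_n,\cdot+x_n)$ converges in $H^1$ for suitable $x_n$. Let $U$ be the solution whose data is the limit.

Proposition \ref{pert} on compact intervals shows that $\|U(t)\|_3\le\de$ for all $t\ge0$. So $\|U\|_{X^\sigma([0,\infty))}<\infty$ by Proposition \ref{vanish}. Applying Proposition \ref{pert} once more, we get $\|\Phi\|_{X^\sigma([t_n,\infty))}<\infty$ for large $n$. This contradicts Step 2.

Hence $\mathcal S(E)<\infty$ for every $E$, and \eqref{bound} follows from \eqref{str2}. If $d=3,4$, then $\sigma=1$, and scattering in $H^1$ follows at once. If $d=2$, apply Lemma \ref{split} with a small parameter $\de'$. On compact subintervals of each of the finitely many intervals that it provides,
\[
\|U\|_{X^1}\lsm M+\de'(\|U\|_{X^1}+M)+\de'^3 .
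\]
Thus $\|U\|_{X^1(\R)}<\infty$, and the solution scatters in $H^1$.
\end{proof}

\end{document}
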